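# Local Well-Posedness and Finite-Time Pinch-Off for the 3D Peskin Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The 3D Peskin problem describes a closed elastic membrane carried by the Stokes flow that it generates. We prove that it develops singularities in finite time. For the Hookean law there are smooth, uniformly bi-Lipschitz initial data, equal to the round sphere outside an arbitrarily small cap, for which a twisted neck pinches off in an arbitrarily short time. We also extend the local theory, at critical regularity, to isotropic elastic energies that satisfy only the Legendre–Hadamard condition. The singular solutions show that the resulting bound on the lifespan is optimal.

## 1. Introduction

A membrane that moves with a viscous fluid, and drives that fluid through its own tension, is the basic object of the immersed boundary method [Pe]. The resulting free boundary problem is nonlocal and parabolic, and its energy is supercritical. García-Juárez, Kuo, Mori and Strain [GKMS] formulated it in three dimensions and solved it for a short time. Later work lowered the regularity of the data and proved global existence near the round sphere. To our knowledge, it has remained unknown whether a smooth solution can break down.

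We show that it can. We also remove the structural restrictions that [GKMS] places on the elastic law.

### 1.1. Description of the problem

The membrane is a map $X(t):\mathbb S^2\to\mathbb R^3$, and the viscosity is $1$ on both sides of it. Its energy is $\int W(\nabla X)\,d\mu$, where $W(A)$ is defined for $A$ of rank two and depends only on $\lambda=|A|$ and $\det A^TA$. As derived in [GKMS], the evolution is
$$\partial_tX=F(X):=\mathcal N(X)\,DW(\nabla X),\tag{1.1}$$
where
$$\mathcal N(X)S(x)=-\,\mathrm{p.v.}\!\int\nabla_y\big[G(X(x)-X(y))\big]\cdot S(y)\,d\mu(y),\qquad G(z)=\frac1{8\pi}\Big(\frac I{|z|}+\frac{z\otimes z}{|z|^3}\Big).$$
A *tension law* is an energy that depends on $\lambda$ alone, with tension $\mathcal T=dW/d\lambda$. The *Hookean* law is $W=\lambda^2/2$.

We call $X$ $K$-bi-Lipschitz if the quotients $|X(x)-X(y)|/|x-y|$ lie in $[1/K,K]$. Their infimum is the arc-chord constant $|X|_*$.

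The main theorem of [GKMS] gives a unique local solution for tension laws with $\mathcal T\in C^3$, $\mathcal T>0$ and $\mathcal T'\ge0$. The data lie in a little Hölder space $h^{1,\alpha}$ and satisfy $|X_0|_*>0$.

### 1.2. Main results

A symmetric tensor $\mathsf B$ is *$\nu$-elliptic* if $\mathsf B[v\otimes\xi,v\otimes\xi]\ge\nu|v|^2|\xi|^2$ for all $v,\xi$. For $\alpha\in(0,1)$ put
$$\|X\|_T=\sup_{0<t\le T}t^\alpha\big(\|X(t)\|_{C^{1,\alpha}}+\|\partial_tX(t)\|_{C^\alpha}\big),\qquad \bar X(t)=e^{t^2\Delta_{\mathbb S^2}}X_0.$$

**Theorem 1.1.** *Let $W\in C^4$, $\alpha\in(0,1)$, $K\ge1$ and $\nu>0$. There are $\epsilon_0,\epsilon_1,C>0$, depending only on these, with the following property. Let $X_0$ be $K$-bi-Lipschitz and let $T\le1$. Suppose that $\|\bar X\|_T\le\epsilon_0$ and that $D^2W(\nabla\bar X)$ is $\nu$-elliptic on $\mathbb S^2\times(0,T]$.*

*Then (1.1) has exactly one solution with $X(0)=X_0$ and $\|X\|_T\le\epsilon_1$. It is $2K$-bi-Lipschitz at each time, and*
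$$\|X\|_t+\|X(t)-\bar X(t)\|_{C^1}\le C\|\bar X\|_t,\qquad 0<t\le T.\tag{1.2}$$
*Data close to $X_0$ in $W^{1,\infty}$ have solutions on the same interval, with Lipschitz dependence in that norm. If $W$ is smooth, then $X$ is smooth for $0<t<T$.*

The standard heat semigroup bounds give $\|\bar X\|_T\lesssim\|X_0\|_{B^1_{\infty,\infty}}$ and $\|\bar X\|_T\lesssim T^\alpha\|X_0\|_{C^{1,\alpha}}$. The smallness hypothesis therefore holds for some $T$ whenever $X_0$ is close enough to a smooth map in $B^1_{\infty,\infty}$. This covers all bi-Lipschitz maps in $C^1$ or $H^2$.

For $C^1$ data it suffices to check ellipticity at $\nabla X_0$. For a tension law, at a matrix with singular values $\lambda_1\ge\lambda_2$, ellipticity means
$$\mathcal T>0,\qquad \lambda_2^2\,\mathcal T+\lambda_1^2\,\lambda\mathcal T'>0.$$
This is automatic for the laws of [GKMS]. At a conformal map the second inequality reads $\lambda\mathcal T'/\mathcal T>-1$. We thus obtain the extension to decreasing tensions anticipated in [GKMS, §1.2], where the condition is printed without the factor $\lambda$. If $D^2W$ is negative on some $v\otimes\xi$, the symbol (4.1) below has a negative eigenvalue, and the frozen problem is ill-posed.

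For the laws of [GKMS], Theorem 1.1 gives the lifespan
$$T\ge c\,\|X_0\|_{C^{1,\alpha}}^{-1/\alpha},\qquad c=c(K,\alpha,W).\tag{1.3}$$
One would like to replace this by $T=\infty$, or at least by a bound that depends on $K$ alone. Our main result is that both statements are false.

**Theorem 1.2.** *Consider the Hookean law. There are constants $K$ and $C_k$ such that, for every small $\varepsilon>0$, there is a smooth $K$-bi-Lipschitz map $X_0^\varepsilon:\mathbb S^2\to\mathbb R^3$ with the following properties.*

1. *It is the identity outside a cap of radius $K\varepsilon$, and $|\nabla^k(X_0^\varepsilon-\mathrm{id})|\le C_k\varepsilon^{1-k}$ for all $k\ge0$.*
2. *Its solution has a maximal time of existence $T_\varepsilon\le\varepsilon$, and*
$$K^{-1}\frac{T_\varepsilon-t}{\varepsilon}\le|X(t)|_*\le K\frac{T_\varepsilon-t}{\varepsilon}.$$
3. *As $t\uparrow T_\varepsilon$, $X(t)$ converges in $C^{1,1/4}(\mathbb S^2)$. The limit collapses one circle of latitude to a point and identifies no other points.*

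So the membrane becomes two topological spheres that touch at a point, while its parametrization stays regular. Since $\|X_0^\varepsilon\|_{C^{1,\alpha}}\lesssim\varepsilon^{-\alpha}$, the bound (1.3) is optimal.

The data are bounded in the critical spaces $C^1$ and $H^2$, so these norms and $K$ do not control the lifespan. They also converge to the round sphere in $W^{1,q}$ for $q<\infty$ and in $H^s$ for $s<2$. Hence the global existence theorem of [GHKMZ], proved for small $W^{1,\infty}$ perturbations, fails in all these supercritical spaces.

The mechanism can be seen on the hyperboloid
$$(s,\theta)\mapsto\big((h+is)e^{i\theta},s\big)\in\mathbb C\times\mathbb R,$$
whose neck has radius $h$. The material lines $\theta=\text{const}$ are straight, so the force stays bounded as $h\to0$. If we bend these lines slightly, they move towards the axis at a speed of order one, and nothing stops them from reaching it.

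The velocity gradient is then of size $1/h$, and the constants in the local theory degenerate. We use that theory only away from the neck. At the neck we use an energy estimate for the material derivative of the velocity. A weighted bound for the Stokes system limits the loss in this estimate to $h^{-11/10}$, which is small enough to keep $dh/dt$ almost constant until $h=0$.

We do not treat unequal viscosities, and the singularity is constructed only for the Hookean law. We also leave open whether some single bi-Lipschitz datum admits no solution at all.

### 1.3. Related results

The two-dimensional theory began with [LT, MRS]. It was extended to critical spaces in [CN, CS, GH], and global solutions under a geometric size condition were found in [TW].

In three dimensions, Chen, Hu and Nguyen [CHN1] proved local well-posedness for tension laws when the datum is close to a smooth map in $W^{1,\infty}$. In [CHN2] they developed a framework with smallness measured in $B^1_{\infty,\infty}$, and their applications include the 2D and 3D Peskin problems. We follow them in using time-weighted Hölder norms and pointwise freezing of coefficients, and we claim no novelty for the class of data in Theorem 1.1. What that theorem adds is the class of energies. García-Juárez, Haziot, Kuo, Mori and Zhou [GHKMZ] proved global existence and convergence to a conformal sphere for Hookean membranes that are Lipschitz-close to the round sphere.

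Several other ideas are borrowed. Lemma 3.1 and the use of the method of continuity follow [GKMS]. The smoothing argument is Angenent's parameter trick [An]. Reaching a geometric singularity through estimates that remain usable at it is the strategy behind splash singularities [CCFGG], although the geometry and the estimates here are different. The material derivative estimate is in the spirit of Hoff [Ho], and Appendix A is a version of Maz'ya's weighted positivity of the bilaplacian [Ma].

### 1.4. Outline

Section 2 fixes notation and recalls two known estimates. Sections 3 and 4 give a localized linear theory, from which Theorem 1.1 follows in Section 5. Section 6 studies the Stokes flow near a thin neck, and Section 7 proves Theorem 1.2. Appendix A contains the weighted inequality.

## 2. Preliminaries

### 2.1. Notation

We write $D_r\subset\mathbb R^2$ and $B_r\subset\mathbb R^3$ for balls about the origin, and $[f]_{\alpha,E}$ for the Hölder seminorm on $E$. The norm of $L^q(\mathbb R^3)$ is $\|f\|_q$, and $L^q(m)$ has the measure $m\,dx$. The space $\dot H^1$ is the completion of $C_c^\infty(\mathbb R^3)$ under $\|\nabla f\|_2$.

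Cylindrical coordinates are $(r,\phi,z)$. A vector field is *axisymmetric* if it commutes with rotations about the $z$-axis, so swirl is allowed. It is *azimuthal* if it is also parallel to $e_\phi$.

### 2.2. Two known estimates

A bounded domain is a *John domain* if each point can be joined to a fixed centre by a curve whose distance to the boundary is at least a constant times the length travelled.

**Lemma 2.1** ([DRS]). *On a John domain $U$ there is a linear operator that assigns to each $f$ of mean zero a field $b$ with zero boundary values and $\operatorname{div}b=f$. For $1<q<\infty$ and every Muckenhoupt weight $m\in A_q$,*
$$\|\nabla b\|_{L^q(m)}\le C\|f\|_{L^q(m)},$$
*where $C$ depends only on $q$, the John constant and the $A_q$ constant.*

By duality, the pressure of a Stokes flow in $U$, normalized to have mean zero, satisfies $\|p\|_{L^2(U)}\lesssim\|\nabla u\|_{L^2(U)}$. We also recall that $|x-x_0|^{-a}\in A_2(\mathbb R^3)$ for $|a|<3$, and that Calderón–Zygmund operators are bounded on $L^2(m)$ for $m\in A_2$ [St, Ch. V].

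**Lemma 2.2.** *Let $\Gamma$ be a graph through the origin with sufficiently small Lipschitz constant. If $u\in H^1(B_{4r})$ solves the homogeneous Stokes system on both sides of $\Gamma$, then*
$$\|\nabla u\|_{L^4(B_r)}^4\lesssim\iint_{(\Gamma\cap B_{4r})^2}\frac{|u(x)-u(y)|^4}{|x-y|^5}+r^{-3}\|\nabla u\|_{L^2(B_{4r})}^4.$$
*Without an interface, the same bound holds with the first term omitted.*

This is the local form of the $W^{1,4}$ estimate for the Dirichlet problem in domains with small Lipschitz constant [GSS]; see also [CL, §5]. To obtain it, subtract the mean from $u$ and multiply by a cutoff. The resulting force lies in $L^2\subset W^{-1,4}$, and the resulting divergence lies in $L^6$.

## 3. Calculus estimates

For a matrix kernel on $\mathbb R^2$ put
$$\|\Theta\|_E=\sup_{x\ne y\in E}\ \sum_{j,k\in\{0,1\}}|x-y|^{1+j+k}\,|\nabla_x^j\nabla_y^k\Theta(x,y)|,$$
and omit $E$ when it is $\mathbb R^2$. Our kernels are linear combinations of compactly supported kernels and of $G_A(x,y)=G(A(x-y))$, with $A$ of rank two. For compactly supported $S\in C^\alpha$ define
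$$\mathcal I_\Theta S(x)=-\lim_{\rho\to\infty}\int_{|y-x|<\rho}\nabla_y\Theta(x,y)\cdot(S(y)-S(x))\,dy.$$

**Lemma 3.1.** *We have $[\mathcal I_\Theta S]_\alpha\lesssim\|\Theta\|[S]_\alpha$. If $D\subset D'$ are concentric discs whose radii have ratio $M\ge10$, then*
$$[\mathcal I_\Theta S]_{\alpha,D}\lesssim\|\Theta\|_{D'}[S]_{\alpha,D'}+M^{\alpha-1}\|\Theta\|[S]_\alpha.$$

*Proof.* Let $d=|x-x'|$. The region $|y-x|\le2d$ contributes $O(\|\Theta\|[S]_\alpha d^\alpha)$ to each of $\mathcal I_\Theta S(x)$ and $\mathcal I_\Theta S(x')$. The difference of the remaining parts is
$$\int_{|y-x|>2d}\big(\nabla_y\Theta(x',y)-\nabla_y\Theta(x,y)\big)\cdot(S(y)-S(x'))\,dy+\int_{|y-x|>2d}\nabla_y\Theta(x,y)\,dy\cdot(S(x)-S(x')).$$
The first integrand is $O(\|\Theta\|[S]_\alpha\, d\,|y-x|^{\alpha-3})$. By the divergence theorem, the second integral is a boundary term on $|y-x|=2d$ of size $O(\|\Theta\|)$. There is no term at infinity, because $G$ is even. This proves the first bound.

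If $x,x'\in D$, values outside $D'$ enter only through the first integral, whose tail carries the factor $M^{\alpha-1}$. ∎

Let $X$ be $C^1$ and $K$-bi-Lipschitz on a chart $D_4$. In a chart we absorb the area density into $S$. Fix $\chi\in C_c^\infty(D_4)$ equal to $1$ on $D_3$, and set
$$\Theta_X(x,y)=\chi(x)\chi(y)G(X(x)-X(y)).$$
Then $\|\Theta_X\|\le C(K)$. Since $G$ is even and $X$ is differentiable, $\mathrm{p.v.}\int\nabla_y\Theta_X\,dy=0$. Hence $\chi\,\mathcal N(X)S=\mathcal I_{\Theta_X}S$ when $S$ is supported in $D_3$. For $\eta\in C_c^\infty(D_2)$ we also have
$$\|\eta\,\mathcal N(X)(\chi S)-\mathcal I_{\Theta_X}(\eta S)\|_{C^\alpha}\lesssim\|S\|_{L^\infty},\tag{3.1}$$
because this commutator has a kernel of size $|x-y|^{-1}$ with $x$-gradient of size $|x-y|^{-2}$.

By the chain rule, $X\mapsto\Theta_X$ is smooth from the $C^1$ norm to the kernel norm. With a partition of unity, it follows that $X\mapsto\mathcal N(X)\in\mathcal L(C^\alpha)$ is smooth on the set of $C^1$ embeddings, with derivatives bounded in terms of $K$. The product and composition rules in $C^\alpha$ then give, for $2K$-bi-Lipschitz maps $X,X'$ that are close in $C^1$,
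$$\|F(X)\|_{C^\alpha}\lesssim\|X\|_{C^{1,\alpha}},\tag{3.2}$$
$$\begin{aligned}&\big\|DF(X)Y-\mathcal N(X')\big(D^2W(\nabla X')\nabla Y\big)\big\|_{C^\alpha}\\&\qquad\lesssim\|X-X'\|_{C^1}\|Y\|_{C^{1,\alpha}}+\big(\|X\|_{C^{1,\alpha}}+\|X'\|_{C^{1,\alpha}}\big)\|Y\|_{C^1}.\end{aligned}\tag{3.3}$$
For smooth $W$ they also give
$$\|D^kF(X)[Y_1,\dots,Y_k]\|_{C^\alpha}\lesssim\sum_i\|Y_i\|_{C^{1,\alpha}}\prod_{j\ne i}\|Y_j\|_{C^1}+\|X\|_{C^{1,\alpha}}\prod_j\|Y_j\|_{C^1}.\tag{3.4}$$

## 4. The frozen-coefficient operator

Let $A$ and $\mathsf B$ be constant, with $\mathsf B$ elliptic. By [GKMS, §4.2], the operator $Z\mapsto-\mathcal I_{G_A}(\mathsf B\nabla Z)$ has the symbol
$$\mathsf L(\xi)=\widehat G_A(\xi)\,\mathsf B(\xi),\qquad\widehat G_A(\xi)=\frac{I+v(\xi)\otimes v(\xi)}{4\sqrt{\det A^TA}\;|(A^TA)^{-1/2}\xi|}.\tag{4.1}$$
Here $v(\xi)$ is a unit vector, smooth and homogeneous of degree zero, and $\mathsf B(\xi)_{kl}=\mathsf B[e_k\otimes\xi,e_l\otimes\xi]$.

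Both factors are symmetric and positive definite. Conjugation by $\widehat G_A^{1/2}$ therefore gives $|e^{-t\mathsf L(\xi)}|\le Ce^{-ct|\xi|}$. Let $P_\ell$ be a Littlewood–Paley projection to $|\xi|\approx1/\ell$. Differentiating the exponential in $\xi$ by Duhamel's formula, we see that the kernel of $P_\ell e^{-t\mathsf L}$ has mean zero and is bounded by
$$Ce^{-ct/\ell}\,\ell^{-2}(1+|y|/\ell)^{-4}.\tag{4.2}$$

**Proposition 4.1.** *Given $K,\nu$, $\alpha\in(0,1)$ and $\sigma\in[0,1)$, there are $M,\omega,T_0,C>0$ with the following property. For $0<t\le T\le T_0$, let $X(t)\in C^1(D_4)$ be $K$-bi-Lipschitz, and let $\mathsf B(t)$ be $\nu$-elliptic with $|\mathsf B|\le K$. Suppose that $(\nabla X,\mathsf B)$ oscillates by at most $\omega$ on each set*
$$\{|y-x_0|\le M^2t\}\times[t/M,t],\qquad x_0\in D_2,\quad t\le T.$$
*Suppose also that $\sup_tt^\sigma\|Y\|_{C^{1,\alpha}(D_4)}<\infty$ and that $\partial_tY=\mathcal N(X)(\chi\mathsf B\nabla Y)+f$ in $D_2$. Then*
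$$\sup_tt^\sigma\big(\|Y\|_{C^{1,\alpha}(D_1)}+\|\partial_tY\|_{C^\alpha(D_1)}\big)\le C\mathsf d,$$
*where*
$$\mathsf d=\|Y(0)\|_{C^{1,\alpha}(D_2)}+\sup_tt^\sigma\big(\|f\|_{C^\alpha(D_2)}+(1+[\mathsf B]_{\alpha,D_4})\|Y\|_{C^1(D_4)}\big).$$

*Proof.* Take $\eta\in C_c^\infty(D_{3/2})$ equal to $1$ on $D_1$, and require $M^2T_0\le1/2$. Put
$$Z=\eta Y,\qquad S=\eta\mathsf B\nabla Y,\qquad\Lambda=\sup_tt^\sigma[\nabla Z]_\alpha.$$
Fix $(x_0,t)$. Let $(A,\mathsf B_0)$ be the value of $(\nabla X,\mathsf B)$ at $(x_0,t)$, or at $(0,t)$ if $x_0\notin D_2$. By (3.1),
$$N:=\partial_\tau Z+\mathsf LZ=\mathcal I_{\Theta_X-G_A}S+\mathcal I_{G_A}(S-\mathsf B_0\nabla Z)+g,\qquad\tau^\sigma[g(\tau)]_\alpha\lesssim\mathsf d.$$
Lemma 3.1 gives $\tau^\sigma[N(\tau)]_\alpha\lesssim\Lambda+\mathsf d$ for all $\tau$.

Let $D$ and $D'$ have centre $x_0$ and radii $Mt$ and $M^2t$, and let $\tau\in[t/M,t]$. If $x_0\in D_2$, then
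$$\|\Theta_X-G_A\|_{D'}\lesssim\omega,\qquad\tau^\sigma[S-\mathsf B_0\nabla Z]_{\alpha,D'}\lesssim\omega\Lambda+\mathsf d.$$
Otherwise $S$ and $Z$ vanish on $D'$. In both cases Lemma 3.1 gives
$$\tau^\sigma[N(\tau)]_{\alpha,D}\lesssim(\omega+M^{\alpha-1})\Lambda+\mathsf d.$$

By Duhamel's formula and (4.2),
$$|P_\ell Z(x_0,t)|\lesssim\ell^{1+\alpha}\mathsf d+\ell^\alpha\!\int_0^t\!e^{-c(t-\tau)/\ell}\tau^{-\sigma}\Big[\mathsf d+\Lambda\Big(\omega+M^{\alpha-1}+\mathbf 1_{\tau<t/M}+\frac{\ell}{Mt}\Big)\Big]d\tau.$$
The integral of $e^{-c(t-\tau)/\ell}\tau^{-\sigma}$ is $O(t^{-\sigma}\min(t,\ell))$ over $(0,t)$, and $O(t^{-\sigma}\ell M^{\sigma-1})$ over $(0,t/M)$. Since $[\nabla Z]_\alpha\approx\sup_\ell\ell^{-1-\alpha}\|P_\ell Z\|_{L^\infty}$, we obtain
$$\Lambda\lesssim\mathsf d+(\omega+M^{\alpha-1}+M^{\sigma-1})\Lambda.$$
Choose $M$ large and $\omega$ small. The bound on $\partial_tZ$ follows from (3.1) and Lemma 3.1. ∎

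## 5. Local well-posedness

*Proof of Theorem 1.1.* Let $\mathbb F$ be the space of continuous functions on $\mathbb S^2\times(0,T]$ with finite norm $\sup_tt^\alpha\|f\|_{C^\alpha}$. Let $\mathbb E_0$ consist of the maps with $\|Y\|_T<\infty$, $\partial_tY\in\mathbb F$ and $Y(0)=0$.

*Step 1: consequences of a small norm.* Integration in time gives $\|X(t)-X(0)\|_{C^\alpha}\lesssim t^{1-\alpha}\|X\|_T$. We combine this with $\|f\|_{C^1}\lesssim\|f\|_{C^\alpha}^\alpha\|f\|_{C^{1,\alpha}}^{1-\alpha}$ to get
$$\|Y(t)\|_{C^1}\lesssim\|Y\|_T\quad(Y\in\mathbb E_0),\qquad\|X(t)-X(\tau)\|_{C^1}\le C_M\|X\|_T\quad(t/M\le\tau\le t).\tag{5.1}$$

Suppose that $X(0)=X_0$ and $\|X\|_T\le3\epsilon_1$. For $|x-y|\ge t$, the difference quotients of $X(t)$ and $X_0$ differ by $O(\epsilon_1)$. In particular $\|X(t)\|_{C^1}\gtrsim1$, so $T^\alpha\lesssim\|X\|_T$. For $|x-y|<t$, move $y$ along the geodesic from $x$ until $|x-y|=t$. This changes the difference quotient of $X(t)$ by $O(t^\alpha\|X(t)\|_{C^{1,\alpha}})=O(\epsilon_1)$. Hence $X(t)$ is $2K$-bi-Lipschitz if $\epsilon_1$ is small. This applies to $\bar X$ as well.

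*Step 2: the linear problem.* Let $\mathsf B=D^2W(\nabla\bar X)$ and $\mathcal S_0Y=\int|x-y|^{-1}\Delta_{\mathbb S^2}Y\,d\mu(y)$. For $\theta\in[0,1]$ put
$$\mathcal L_\theta Y=\partial_tY-\theta\,\mathcal N(\bar X)(\mathsf B\nabla Y)-(1-\theta)\mathcal S_0Y.$$
The operator $\mathcal S_0$ has the form treated in Section 3, and its frozen symbol is scalar and elliptic. The proof of Proposition 4.1 therefore applies to $\mathcal L_\theta$, uniformly in $\theta$.

By (5.1), the oscillation hypothesis holds for small $\epsilon_0$. Also $t^\alpha(1+[\mathsf B]_\alpha)\lesssim\epsilon_0$. We apply the proposition with $\sigma=\alpha$ in finitely many charts. The contribution from outside a chart is $O(\|Y\|_{C^1})$ in $C^\alpha$, and we include it in $f$. For $Y\in\mathbb E_0$ this gives
$$\|Y\|_T\le C\|\mathcal L_\theta Y\|_{\mathbb F}+C\epsilon_0\|Y\|_T,$$
and the last term is absorbed.

The operator $\mathcal L_0$ is onto. Indeed, average $f\in\mathbb F$ over $SO(3)$ against nonnegative polynomial approximate identities. The averages are bounded in $\mathbb F$ and involve finitely many spherical harmonics, on which $\mathcal S_0$ is diagonal. Solve the resulting ODEs, and pass to the limit using the estimate and the Arzelà–Ascoli theorem. By the method of continuity, $\mathcal L_1:\mathbb E_0\to\mathbb F$ has an inverse of norm at most $C$.

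*Step 3: the fixed point.* Put $\mathcal R(Y)=\partial_t(\bar X+Y)-F(\bar X+Y)$, and take $\epsilon_0\le\epsilon_1$. By (3.2), (3.3) and (5.1),
$$\|\mathcal R(0)\|_{\mathbb F}\le C\|\bar X\|_T,\qquad\|D\mathcal R(Y)-\mathcal L_1\|\le C\epsilon_1\quad\text{for }\|Y\|_T\le2\epsilon_1.$$
Choose $\epsilon_1$ small and then $\epsilon_0\ll\epsilon_1$. The map $Y\mapsto Y-\mathcal L_1^{-1}\mathcal R(Y)$ is a contraction of this ball, and its fixed point has norm at most $C\|\bar X\|_T$. This proves existence and uniqueness. The same argument on $[0,t]$ gives (1.2).

A change of $X_0$ in $W^{1,\infty}$ changes $\bar X$ by at most a proportional amount, both in $\|\cdot\|_T$ and in $L^\infty_tC^1$. The contraction persists with the same $\mathcal L_1$, which gives the Lipschitz dependence.

*Step 4: smoothness.* Let $a$ be close to $1$ and let $\Omega$ be a small antisymmetric matrix. On a slightly shorter interval, $\widetilde X(x,t)=X(e^{t\Omega}x,at)$ is the unique small solution of
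$$\partial_t\widetilde X=aF(\widetilde X)+\Omega x\cdot\nabla\widetilde X,\qquad\widetilde X(0)=X_0.$$
By (3.4), (5.1) and the implicit function theorem, it depends smoothly on $(a,\Omega)$. For $t>0$ the map $(a,\Omega)\mapsto(e^{t\Omega}x,at)$ is a submersion, so $X$ is smooth. ∎

## 6. Stokes flow near a twisted neck

From now on the law is Hookean. Dilating space and time by $L=1/\varepsilon$ turns (1.1) into the same equation on a sphere $\Sigma$ of radius $L$. **Constants in Sections 6 and 7 are independent of the large parameter $L$ and of the neck radius $h$**, unless we say otherwise.

For a smooth embedding $X$ with image $\Gamma$, let $(u,p)$ be the decaying Stokes flow generated by the force $\Delta_\Sigma X\,d\mu$ placed on $\Gamma$. It is smooth up to $\Gamma$ from both sides, $u$ is continuous, and $V:=u\circ X=F(X)$. For $\varphi\in\dot H^1$,
$$\int\big(\nabla u:\nabla\varphi-p\operatorname{div}\varphi\big)\,dx=-\langle X,\varphi\circ X\rangle,\qquad\langle X,Z\rangle:=\int_\Sigma\nabla X:\nabla Z\,d\mu.\tag{6.1}$$

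### 6.1. The geometry

Place the north pole of $\Sigma$ at $-10e_3$. We use conformal coordinates $(s,\theta)$ in which the inclusion of $\Sigma$ is
$$\iota_L=\frac{\big(e^{-s}e^{i\theta},\,-e^{-2s}/(2L)\big)}{1+e^{-2s}/(4L^2)}-10e_3.$$
An *equivariant* map has the form $X=(w(s)e^{i\theta},z(s))$, and $\mathsf x=(w,z)\in\mathbb C\times\mathbb R$ is its *profile*. The profile of $V$ is denoted by $\mathsf v$. For equivariant maps,
$$\langle X,X\rangle=2\pi\int\big(|\mathsf x'|^2+|w|^2\big)\,ds.$$

Fix a smooth profile equal to
$$(e^{-s},-10)\ \text{ for }s\le-10,\qquad(is,s)\ \text{ for }|s|\le4,\qquad(e^{-s},10)\ \text{ for }s\ge10.$$
We choose it so that the plane curve $(|w|,z)$ is injective and, for $|s|\ge4$, is regular with $w\ne0$ and $|w|^2+z^2>25$. It describes a drop attached to a deformed plane at the vertex of a double cone. Add $\iota_L-\iota_\infty$, multiplied by a cutoff equal to $1$ for $s\le-11$ and to $0$ for $s\ge-10$. The result is a smooth map $\Phi:\Sigma\to\mathbb R^3$, equal to the identity for $s\le-11$.

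Let $\delta_0$ be a small constant. If $X$ is equivariant and $\|X-\Phi\|_{C^1(\Sigma)}\le\delta_0$, then $\operatorname{Im}w$ has exactly one zero $s_*$ in $[-4,4]$. Put $h=w(s_*)$, so that $|h|\le\delta_0$.

**Definition 6.1.** Such a map $X$ is *admissible* if it is smooth and $h>0$.

In the rest of this section $X$ is admissible, and we move the origin along the axis so that $z(s_*)=0$. Put $I=[-2,2]$ and $R(s)=|h+i(s-s_*)|$. For $|s|\le4$,
$$\mathsf x(s)=\big(h+i(s-s_*),\,s-s_*\big)+O(\delta_0|s-s_*|),\qquad\mathsf x'=(i,1)+O(\delta_0).$$
So the neck is a surface $r=\varrho(z)$ with
$$\varrho=(1+O(\delta_0))\sqrt{h^2+z^2},\qquad\varrho'=\frac z{\sqrt{h^2+z^2}}+O(\delta_0).$$
Away from the neck, $X$ is a small $C^1$ perturbation of a uniformly smooth embedding. This has the following consequences.

**(G1)** For $|s|,|s'|\le4$ we have $|X(s,\theta)|\approx R(s)$ and
$$|X(s,\theta)-X(s',\theta')|\approx|s-s'|+R(s)|e^{i\theta}-e^{i\theta'}|.$$
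If $|s(x)|\ge1/2$, then $|X(x)-X(y)|\approx|x-y|$ for all $y\in\Sigma$. In particular $|X|_*\approx h$.

**(G2)** For small $c$, in the ball of radius $c\min(1,|x|)$ about $x\in\Gamma$, the surface is a graph with Lipschitz constant $O(c+\delta_0)$.

**(G3)** For $s\in I$ and $|\tau|<R/10$, the map $(s,\tau,\theta)\mapsto X(s,\theta)+\tau e_r$ gives coordinates in which the Euclidean metric is comparable to $ds^2+d\tau^2+R^2d\theta^2$. A function $\mathsf y(s,\tau)=(y_1,y_2)\in\mathbb C\times\mathbb R$ defines the axisymmetric field $(y_1e^{i\theta},y_2)$, whose gradient is $O(|\nabla\mathsf y|+|\mathsf y|/R)$.

**(G4)** The surface $\Gamma$ and the disc $\{z=0,\ r\le h\}$ cut each of $B_3$ and $B_{5L}$ into three John domains with uniform constants.

To see (G4), start from a point near the origin. In the exterior, move horizontally away from the axis. In the interior, move in the direction $-e_r\pm e_3/2$, away from the disc, and then follow the axis. Away from the origin the domains are uniformly Lipschitz, and near the round part of $\Gamma$ one moves along the normals of $\Sigma$.

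We call the three parts of $B_{5L}$ the drop $\Omega_+$, the main body $\Omega_-$ and the exterior $\Omega_e$. Fix a smooth field $b_+$ supported near the top of the drop, with $\int_{\Omega_+}\operatorname{div}b_+\approx1$.

**Lemma 6.2.** *Let $q\in\{4/3,2\}$ and $f\in L^q(\mathbb R^3)$. There is a field $b$, given by a linear operator independent of $q$, with $\operatorname{div}b=f$ and $\|\nabla b\|_q\lesssim\|f\|_q$. On $\Gamma$ it has the form*
$$b=c_+b_++c_-x,\qquad|c_+|\lesssim\|f\|_q,\qquad|c_-|\lesssim L^{-3}\|f\|_{L^1(\Omega_-)}\lesssim L^{-3/q}\|f\|_q.$$

*Proof.* Let $\chi_L$ be a cutoff between $B_{3L}$ and $B_{4L}$. By Hardy's inequality, the gradient of $(1-\chi_L)\nabla\Delta^{-1}f$ is bounded in $L^q$ by $C\|f\|_q$. Subtracting the divergence of this field, we may assume that $f$ is supported in $B_{4L}$.

Next subtract multiples of the divergences of $\chi_Lx$, $b_+$ and $(1-\chi_L)x/|x|^3$, to cancel in turn the means over $\Omega_-$, $\Omega_+$ and $\Omega_e$. The three coefficients are bounded by $\|f\|_q$ times $CL^{-3/q}$, $C$ and $CL^{3-3/q}$, so each corrector obeys the gradient bound. Finally, apply Lemma 2.1 in the three domains. ∎

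### 6.2. A weighted estimate

Set $\beta=19/20$.

**Lemma 6.3.** *Let $u\in\dot H^1$ be axisymmetric and divergence free, and let $(u,p)$ solve the homogeneous Stokes system in $B_2\setminus\Gamma$. Suppose that the trace of $u$ on $\Gamma\cap B_2$ is given by a profile $\mathsf v\in H^{3/4}(I)$. Then*
$$\int\frac{|\nabla u|^2}{(|x|+h)^\beta}\,dx\lesssim\mathsf d^2,\qquad\mathsf d=\|\mathsf v\|_{H^{3/4}(I)}+\|\nabla u\|_2+\|p\|_{L^2(B_2)}.$$

*Proof.* Let $M\ge10$ be a constant to be chosen, and take $\delta_0\le1/(4M)$. We use the weight $m=|x-Mhe_3|^{-\beta}$. Its pole lies inside $\Omega_+$, where $u$ is smooth, so $\nabla u\in L^2(m)$. Until the last line, constants do not depend on $M$.

*Step 1: a solenoidal extension.* Cut off $\mathsf v$ between $|s|=3/2$ and $|s|=7/4$. Extend it to a function $\mathsf y(s,\tau)$ supported in $|s|\le7/4$, with $\|\mathsf y\|_{H^1}+\|\mathsf y\|_{L^\infty}\lesssim\|\mathsf v\|_{H^{3/4}}$. Multiply by a cutoff in $10\tau/R$. By (G3) this defines a field $u_1$, supported in $B_3$, with
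$$\int m|\nabla u_1|^2\lesssim\iint_{|\tau|<R}\big(|\nabla\mathsf y|^2+R^{-2}|\mathsf y|^2\big)R^{1-\beta}\,d\tau\,ds\lesssim\|\mathsf v\|_{H^{3/4}}^2.$$

Apply Lemma 2.1 in the three parts of $B_3$ to replace $\operatorname{div}u_1$ by smooth bumps supported in $B_3\setminus B_2$. Apply it again in that shell to remove the bumps, and average over rotations. We obtain an axisymmetric, divergence-free field $\tilde u\in H_0^1(B_3)$ with
$$\tilde u=u\ \text{ on }\Gamma\cap B_2,\qquad\|\nabla\tilde u\|_2\lesssim\|\nabla\tilde u\|_{L^2(m)}\lesssim\|\mathsf v\|_{H^{3/4}}.$$

*Step 2: the flux through the neck.* Put $v=u-\tilde u$. As in Lemma A.1, centred at $Mhe_3$, write
$$v=\operatorname{curl}\Psi+v^\phi,\qquad v^m=\operatorname{curl}(m\Psi)+mv^\phi,$$
with $\Psi$ and $v^\phi$ azimuthal. The quantity $2\pi r\Psi\cdot e_\phi$ is the flux of $v$ through a horizontal disc. Since $v=0$ on $\Gamma\cap B_2$, we have there
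$$v^\phi=0,\qquad\operatorname{curl}\Psi=0,\qquad\Psi=\kappa e_\phi/r$$
for a constant $\kappa$. The trace and Poincaré inequalities at scale $h$ give
$$|\kappa|\lesssim h^{3/2}\|\nabla v\|_{L^2(B_{3h})}\lesssim h^{3/2}m(0)^{-1/2}\|\nabla v\|_{L^2(m)}.\tag{6.2}$$

Let $\zeta$ be smooth, equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,\infty)$. Define
$$\Psi_0=\zeta\Big(\frac r{\sqrt{h^2+z^2}}\Big)\frac{e_\phi}r,\qquad E=\operatorname{curl}\big((m-m(0))\Psi_0\big),\qquad\varphi=v^m-\kappa E.$$
The field $\varphi$ is divergence free. Since $\operatorname{curl}(e_\phi/r)=0$, on $\Gamma\cap B_2$ we have $\varphi=\nabla m\times(\Psi-\kappa\Psi_0)=0$.

On the support of $\Psi_0$ we have $|x|\ge h/4$ and $|x-Mhe_3|\approx|x|+Mh$. Hence
$$|\nabla E|+\frac{|E|}{|x|}\lesssim\frac{m(0)}{|x|^3}\min\Big(1,\frac{|x|}{Mh}\Big),\qquad\int\frac{|\nabla E|^2}m\lesssim\frac{m(0)}{M^2h^3}.$$
With (6.2), this gives $\|\kappa\nabla E\|_{L^2(1/m)}\lesssim M^{-1}\|\nabla v\|_{L^2(m)}$. We can therefore fix $M$ so large that Lemma A.1 yields
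$$\|\nabla v\|_{L^2(m)}^2\lesssim\int\nabla v:\nabla\varphi,\qquad\|\nabla\varphi\|_{L^2(1/m)}\lesssim\|\nabla v\|_{L^2(m)}.\tag{6.3}$$

*Step 3: testing the equation.* Outside $B_1$, the $L^2$ norms of $\nabla\varphi$ and $\varphi/|x|$ are $O(\|\nabla v\|_2)$. This follows from (A.1) with exponent zero and from $|\kappa|m(0)\lesssim\|\nabla v\|_2$.

Let $\chi$ be a cutoff between $B_1$ and $B_2$. The field $\chi\varphi$ vanishes on $\Gamma$. It lies in $H^1$ away from the pole of $m$, and in $W^{1,1}$ near it, so it is a valid test field. Thus
$$\int\nabla u:\nabla\varphi=\int p\,\varphi\cdot\nabla\chi+\int\nabla u:\nabla\big((1-\chi)\varphi\big)=O(\mathsf d^2).$$
Now (6.3) gives $\|\nabla v\|_{L^2(m)}^2\lesssim\mathsf d^2+\mathsf d\|\nabla v\|_{L^2(m)}$. The lemma follows because $m\gtrsim(|x|+h)^{-\beta}$. ∎

### 6.3. Estimates for the flow generated by the membrane

**Proposition 6.4.** *Let $(u,p)$ be the flow in (6.1). Put $H=\langle V,V\rangle$, and let $V_1$ be the $C^{3/4}$ norm of $V$ on $\{|s|\ge1\}\subset\Sigma$. Then*
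$$\|p\|_4+\|\mathsf x'\|_{C^{1/2}(I)}\lesssim1+\|\nabla u\|_4,\tag{6.4}$$
$$\|\nabla u\|_4^4\lesssim h^{-11/10}\big(1+\|\nabla u\|_2+\|\mathsf v\|_{H^{3/4}(I)}\big)^4+H^2+V_1^2H.\tag{6.5}$$
*Moreover, for every $\varphi\in\dot H^1$,*
$$\int_0^{2\pi}\!\!\int_I|\varphi\circ X|^2\,ds\,d\theta\lesssim\|\nabla\varphi\|_2^2.\tag{6.6}$$

*Proof. The pressure.* Test (6.1) with the field of Lemma 6.2, for $f\in C_c^\infty$. Since $\langle X,X\rangle\lesssim L^2$,
$$\Big|\int pf\Big|\lesssim\int|\nabla u||\nabla b|+|c_+|+L^2|c_-|.$$
For $q=4/3$ we have $L^2|c_-|\lesssim L^{-1/4}\|f\|_{4/3}$, which bounds $\|p\|_4$. Taking $q=2$ and $f$ supported in $B_2$ gives
$$\|p\|_{L^2(B_2)}\lesssim1+\|\nabla u\|_2.\tag{6.7}$$

*The profile.* Take two adjacent intervals of length $\ell$ in $I$. Let $\mathsf y(s)$ be a constant unit vector times the tent function of height one on their union. Extend it through (G3), with a cutoff in $10\tau/\min(\ell,R)$. The resulting field satisfies
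$$\int|\nabla\varphi|^{4/3}\lesssim\int_{\operatorname{supp}\mathsf y}R\min(\ell,R)^{-1/3}\,ds\lesssim\ell^{2/3}.$$
By (6.1), the averages of $\mathsf x'$ over the two intervals differ by at most $C\ell^{1/2}(1+\|\nabla u\|_4+\|p\|_4)$. Summing over dyadic scales completes the proof of (6.4).

*The velocity gradient.* Cover $\mathbb R^3$ by balls with radii comparable to $\min(1,|x|+h)$, whose fourfold dilates have bounded overlap. By (G2), we may arrange that Lemma 2.2 applies to each ball.

Since $3-2\beta=11/10$, Lemma 6.3 and (6.7) bound the sum of the terms $r^{-3}\|\nabla u\|_{L^2}^4$ by the first term of (6.5). For balls away from the origin we use only $\|\nabla u\|_2$.

It remains to sum the trace terms. Suppose a ball is centred at $X(s,\theta)$ with $|s|\le3/2$. Rescale by $R(s)$, and use (G1) and $H^1(\mathbb R)\subset W^{3/4,4}(\mathbb R)$. The trace term is at most a constant times
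$$R^{-1}\|\mathsf v\|_{L^\infty(I)}^4+R\Big(\int_{I'}|\mathsf v'|^2\Big)^2,$$
where $I'$ is the corresponding interval of $s$. There are boundedly many balls for each dyadic value of $R\ge h$. These terms therefore sum to $O(h^{-1}\|\mathsf v\|_{H^{3/4}}^4+H^2)$.

Any other ball centred on $\Gamma$ corresponds to a patch $U\subset\{|s|\ge1\}$ of unit size. Its trace term is at most
$$CV_1^2\iint_{U^2}\frac{|V(x)-V(y)|^2}{|x-y|^{7/2}}\lesssim V_1^2\int_U|\nabla V|^2.$$
Summing proves (6.5).

*The trace.* The area element of the neck is comparable to $R\,ds\,d\theta$. The scaled trace inequality on the same balls bounds the left side of (6.6) by $C\int(|\nabla\varphi|^2+|\varphi|^2/|x|^2)$. Hardy's inequality finishes the proof. ∎

## 7. Finite-time pinch-off

### 7.1. The initial data

We need a neck that closes at a definite speed, with a velocity profile that does not oscillate at the scale $h$. We prescribe the velocity on an exact hyperboloid, compute the force that produces it, and bend the material lines to supply that force.

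**Proposition 7.1.** *There is $\delta>0$ such that, for every small $h>0$, there is an admissible $X_0$ with neck radius $h$ and $s_*=0$ that has the following properties.*

1. *The map $X_0-\Phi$ is independent of $L$, is supported in $|s|\le4$, and has $C^1$ norm at most $\delta_0/2$. On $|s|\ge1/2$ it is bounded in every $C^k$.*
2. *Its flow satisfies $\|\nabla u_0\|_2+\|\mathsf v_0\|_{H^1(I)}+\langle V_0,V_0\rangle\lesssim1$.*
3. *The complex component of $\mathsf v_0(0)$ is $-\delta+O(h^{19/20})$.*

*Proof. Step 1: the force.* Let $\Phi_h=\Phi+h\chi_0(s)(e^{i\theta},0)$, where $\chi_0\in C_c^\infty(-4,4)$ equals $1$ on $[-3,3]$. Inside $B_3$ its image $\Gamma_h$ is an exact hyperboloid.

Let $\bar u$ minimize the Dirichlet integral among divergence-free fields in $H_0^1(B_3)$ whose trace on $\Gamma_h\cap B_2$ has the profile $(-1,0)$. Step 1 of Lemma 6.3 provides a competitor, so $\|\nabla\bar u\|_2\lesssim1$. By uniqueness, $\bar u$ commutes with rotations about the $z$-axis and with the half-turn about the $x_1$-axis. The half-turn acts on $\Gamma_h\cap B_3$ by $(s,\theta)\mapsto(-s,-\theta)$. Any field with both symmetries vanishes at the origin.

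Normalize the pressure $\bar p$ to have mean zero on both components of $B_3\setminus\Gamma_h$. By symmetry, it has mean zero on each half of the inner component. So (G4) gives $\|\bar p\|_{L^2(B_3)}\lesssim1$, and Lemma 6.3 applies with $\mathsf d\lesssim1$.

Put $\gamma=(1-\beta)/2=1/40$. At the scale $|x|+h$, the hyperboloid and the boundary data are uniformly smooth. Interior and boundary regularity for the Stokes system therefore give
$$|\nabla^{k+1}\bar u|+|\nabla^k\bar p|\le C_k(|x|+h)^{-1-k-\gamma}\quad\text{in }B_1\setminus\Gamma_h,\qquad k\ge0.$$
The bound on $\bar p$ itself comes from integrating $\nabla\bar p$ along the curves used for (G4). Thus, in $B_1$, $-\Delta\bar u+\nabla\bar p$ is a force $\bar F\,ds\,d\theta$ on $\Gamma_h$. Its profile satisfies $|\bar{\mathsf f}^{(k)}|\le C_kR^{-k-\gamma}$.

Let $\chi\in C_c^\infty(-1/2,1/2)$ be even and equal to $1$ on $[-1/4,1/4]$. Let $Z$ be the equivariant map with profile
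$$\chi(s)\int_0^s(s-s')\,\bar{\mathsf f}(s')\,ds'.$$
The $k$-th derivative of this profile is $O(R^{2-k-\gamma})$, and $Z$ has the half-turn symmetry. Define $X_0=\Phi_h+\delta Z$. Property 1 holds for a small fixed $\delta$.

*Step 2: the velocity at the neck.* A constant normal force on a closed surface generates no velocity. So we may add $(2/L)\,n\,dA$ to $\Delta_\Sigma X_0\,d\mu$, where $n$ is the outer normal. This cancels the force for $s\le-11$. The total force is then
$$(\delta\chi\bar F+F_1)\,ds\,d\theta.$$
On $I$, the $k$-th derivative of the profile of $F_1$ is $O(R^{1-k})$. Elsewhere $F_1\,ds\,d\theta$ has a uniformly smooth density with uniformly bounded support.

Write $\mathcal G_X[F](x)=\iint G(X(x)-X(y))F(y)\,ds\,d\theta$. Then
$$V_0=\delta\,\mathcal G_{\Phi_h}[\chi\bar F]+\delta\,(\mathcal G_{X_0}-\mathcal G_{\Phi_h})[\chi\bar F]+\mathcal G_{X_0}[F_1].\tag{7.1}$$
We evaluate this at a point $x$ where $R=R(x)$ is small.

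The difference between $\bar u$ and the flow generated by $\chi\bar F$ on $\Gamma_h$ solves the homogeneous Stokes system in $B_{1/4}$. It is bounded in $L^1$ there and vanishes at the origin. So the first term of (7.1) has the profile $(-\delta,0)+O(R)$.

For the other terms put $X^\tau=\Phi_h+\tau Z$, $0\le\tau\le\delta$, and
$$k_\tau(x,y)=G(X^\tau(x)-X^\tau(y))-G(X^\tau(y)).$$
Replacing the kernel of $\mathcal G_{X^\tau}$ by $k_\tau$ subtracts the velocity at the origin. For $\chi\bar F$ this velocity is zero by symmetry. For $F_1$ it is $ce_3$ with $c=O(1)$.

For $y$ in the neck, let $\rho=R(y)$ and $d=|\Phi_h(x)-\Phi_h(y)|$. By (G1), $|Z(x)-Z(y)|\lesssim(R+\rho)^{1-\gamma}d$. Hence
$$\begin{aligned}|k_\tau|&\lesssim d^{-1}+\rho^{-1},&\quad|\partial_\tau k_\tau|&\lesssim R^{1-\gamma}d^{-1}+\rho^{-\gamma}&\quad&(\rho\le10R),\\|k_\tau|&\lesssim R\rho^{-2},&|\partial_\tau k_\tau|&\lesssim R\rho^{-1-\gamma}&&(\rho>10R).\end{aligned}$$
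A dyadic zone in $\rho$ has $ds\,d\theta$-measure $O(\rho)$. By (G1), the integral of $d^{-1}$ over it is $O(\rho/(\rho+R))$. Summing over zones, the second term of (7.1) is $O(R^{1-2\gamma})$. The third is $ce_3+O(R\log(1/R))$, where the part of $F_1$ outside the neck contributes $O(R)$ to the error. Therefore
$$|\mathsf v_0(s)-(-\delta,c)|\lesssim R^{1-2\gamma},\tag{7.2}$$
which gives property 3.

*Step 3: derivatives.* On $I$ we have $|\mathsf v_0^{(k)}|\le C_kR^{-k-\gamma}$. Indeed, after dilation by $1/R$, the zone $\rho\approx R$ is a uniformly smooth surface. It carries a density whose derivatives are $O(R^{-\gamma})$, and single layer potentials on smooth surfaces preserve smoothness. The other zones contribute at most
$$C\sum_\rho\rho^{1-\gamma}(\rho+R)^{-1-j}\lesssim R^{-j-\gamma}$$
to $\nabla^ju_0$.

Interpolating between (7.2) and the case $k=3$, on intervals of length comparable to $R$, gives
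$$|\mathsf v_0'|\lesssim R^{-1+\frac23(1-2\gamma)-\frac13\gamma}=R^{-3/8}.$$
So $\mathsf v_0$ is bounded in $H^1(I)$. On the rest of $\{s\ge-12\}$, $V_0$ is uniformly smooth, and on $\{s\le-12\}$ we have $|\nabla u_0|\lesssim|x|^{-2}$. This bounds $\langle V_0,V_0\rangle$. Finally,
$$\|\nabla u_0\|_2^2=\iint(\delta\chi\bar F+F_1)\cdot V_0\,ds\,d\theta\lesssim1.\qquad∎$$

### 7.2. Two estimates along the flow

Take the datum of Proposition 7.1 with neck radius $h_0$. By Theorem 1.1 with $\alpha=3/4$, it has a maximal solution on an interval $[0,T^*)$. This solution is embedded, and it is smooth for $t>0$. By (1.2) it is locally bounded in $C^{1,3/4}$ on $[0,T^*)$, and by uniqueness it is equivariant.

We also have $V\in C([0,T^*);C^1)$. Only $t=0$ needs an argument, and here constants may depend on $h_0$ and $L$. Let $O$ be a rotation of $\Sigma$ close to the identity. Then $Y=X\circ O-X$ solves
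$$\partial_tY=\mathcal N(X)\nabla Y+f,\qquad\|f\|_{C^{3/4}}\lesssim\|Y\|_{C^1}.$$
Apply Proposition 4.1 with $\sigma=0$ on a short interval, and absorb $\|Y-Y(0)\|_{C^1}$ by (5.1). This gives $\|V\circ O-V\|_{C^{3/4}}\lesssim|O-\mathrm{Id}|$. So $V$ is bounded in $C^{1,3/4}$ near $t=0$, and continuity in $C^1$ follows by interpolation. In particular, $H=\langle V,V\rangle$ and $\|\nabla u\|_2^2=-\langle X,V\rangle$ are continuous on $[0,T^*)$.

**Lemma 7.2.** *There is $T_1>0$ with the following property. Suppose that $X$ is admissible and $\|\nabla u\|_2\lesssim1$ on $[0,t]$, where $t<\min(T_1,T^*)$. Then, on $\{|s|\ge1\}$,*
$$\|X(t)-X_0\|_{C^{1,3/4}}+\|V(t)\|_{C^{3/4}}\lesssim1.$$

*Proof.* Take an isothermal chart of small fixed size, centred in $\{|s|\ge1\}$ and rescaled to $D_4$. In $D_2$,
$$\partial_tX=\mathcal N(X)(\chi\nabla X)+u_1\circ X,\qquad u_1(\xi)=-\int_\Sigma\nabla_y[G(\xi-X(y))]\cdot(1-\chi)\nabla X\,d\mu.$$
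By (G1), near $X(D_2)$ we have $|\nabla u_1|\lesssim\int_\Sigma(1+|x-y|)^{-3}d\mu(y)\lesssim1$. The difference $u-u_1$ is locally bounded in $L^1$, and $\|u\|_6\lesssim1$. Hence $\|u_1\circ X\|_{C^1(D_2)}\lesssim1$.

Apply Proposition 4.1 to $X$ minus a constant, with $\mathsf B=\mathrm{Id}$, $\alpha=3/4$ and $\sigma=0$. The oscillation of $\nabla X$ is $O(\delta_0+M^2T_1)$, which is below $\omega$ if $\delta_0$ and $T_1$ are small. ∎

Let a dot denote the material derivative $\partial_t+u\cdot\nabla$. Put
$$J=\|\nabla\dot u\|_2,\qquad Q=1+\|\nabla u\|_4^2.$$

**Lemma 7.3.** *At every positive time at which $X$ is admissible,*
$$\frac{dH}{dt}+J^2\lesssim Q^2+H,\qquad\Big|\frac d{dt}\|\nabla u\|_2\Big|\le J+Q,\qquad\|\partial_t\mathsf v\|_{L^2(I)}\lesssim J.$$

*Proof.* The field $\dot u$ is smooth on both sides of $\Gamma$, and both of its traces equal $\partial_tV$. Hence $\dot u\in\dot H^1$, and the third bound is (6.6).

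The flow map of $u$ is bi-Lipschitz and preserves volume. Also $(\nabla f)^{\displaystyle\cdot}=\nabla\dot f-\nabla f\,\nabla u$. This gives the second bound, and it shows that $\operatorname{div}\dot u=\operatorname{tr}(\nabla u\nabla u)$.

Differentiate (6.1) in time with a test field transported by the flow, so that $\varphi\circ X$ is constant in time. For every $\varphi\in\dot H^1$ we obtain
$$\begin{aligned}&\int\big(\nabla\dot u:\nabla\varphi-\dot p\operatorname{div}\varphi\big)+\langle V,\varphi\circ X\rangle\\&\qquad=\int\big((\nabla u\nabla u):\nabla\varphi+\nabla u:(\nabla\varphi\nabla u)-p\operatorname{tr}(\nabla\varphi\nabla u)\big).\end{aligned}$$
By (6.4), the right side is $O(Q\|\nabla\varphi\|_2)$.

Choose $\varphi=\dot u-b$, where $b$ comes from Lemma 6.2 with $q=2$ and $f=\operatorname{tr}(\nabla u\nabla u)$. Then $\operatorname{div}\varphi=0$ and $\|\nabla b\|_2\lesssim Q$. Moreover,
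$$|\langle V,b\circ X\rangle|\lesssim\sqrt H\,(|c_+|+L|c_-|)\lesssim\sqrt H\,Q.$$
Therefore $J^2+\frac12\,dH/dt\lesssim JQ+Q^2+\sqrt H\,Q$, and Young's inequality gives the first bound. ∎

### 7.3. Proof of Theorem 1.2

*Step 1: the bootstrap assumptions.* Let $t_1\le T^*$ be maximal such that, on $[0,t_1)$,
$$\|X-X_0\|_{C^1}+\|\mathsf v-\mathsf v_0\|_{H^{3/4}(I)}+\big|\|\nabla u\|_2-\|\nabla u_0\|_2\big|\le h_0^{1/40},\qquad H\le h^{-1/2}.\tag{7.3}$$
For small $h_0$ we have $t_1>0$, by Proposition 7.1 and continuity. On $[0,t_1)$ the solution is embedded, so $h(t)$ cannot vanish. Thus $X(t)$ is admissible.

Differentiating $w(s_*(t),t)=h(t)$ gives
$$\frac{dh}{dt}=\operatorname{Re}\partial_tw-\frac{\operatorname{Re}w'}{\operatorname{Im}w'}\operatorname{Im}\partial_tw\qquad\text{at }s=s_*.$$
By (7.3), $|s_*|\lesssim h_0^{1/40}$. Since $H^{3/4}(I)\subset L^\infty$ and $\mathsf v_0$ is bounded in $C^{1/2}(I)$, Proposition 7.1 gives $\partial_tw(s_*,t)=-\delta+o(1)$ as $h_0\to0$. Hence
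$$-2\delta\le\frac{dh}{dt}\le-\frac\delta2,\qquad t_1\le\frac{2h_0}\delta.\tag{7.4}$$

In particular, Lemma 7.2 applies. Now (6.5) and (7.3) give $Q^2\lesssim h^{-11/10}$. Integrating the first bound of Lemma 7.3 with the help of (7.4), we find
$$H(t)+\int_0^tJ^2\,d\tau\lesssim h(t)^{-1/10}.\tag{7.5}$$
This improves the second assumption in (7.3).

*Step 2: summation over dyadic neck sizes.* Let $h_j=2^{-j}h_0$. The times at which $h_{j+1}\le h\le h_j$ form an interval of length $O(h_j)$. For $t,t'$ in it, Lemma 7.3 and (7.5) give
$$\|\mathsf v(t)-\mathsf v(t')\|_{L^2(I)}+\big|\|\nabla u(t)\|_2-\|\nabla u(t')\|_2\big|\lesssim h_j^{9/20},\qquad\|\mathsf v(t)\|_{H^1(I)}\lesssim h_j^{-1/20}.$$
Since $\partial_t\mathsf x'=\mathsf v'$, the last bound and (6.4) also give
$$\|\mathsf x'(t)-\mathsf x'(t')\|_{L^2(I)}\lesssim h_j^{19/20},\qquad\|\mathsf x'(t)\|_{C^{1/2}(I)}\lesssim h_j^{-11/40}.$$
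We use the interpolation inequalities
$$\|f\|_{H^{3/4}}\lesssim\|f\|_{L^2}^{1/4}\|f\|_{H^1}^{3/4},\qquad\|f\|_{C^{1/4}}\lesssim\|f\|_{L^2}^{1/4}\|f\|_{C^{1/2}}^{3/4}$$
on $I$. Together with $\|\mathsf v\|_{L^\infty(I)}\lesssim1$, they yield
$$\|\mathsf v(t)-\mathsf v(t')\|_{H^{3/4}(I)}\lesssim h_j^{3/40},\qquad\|\mathsf x(t)-\mathsf x(t')\|_{C^{1,1/4}(I)}\lesssim h_j^{1/32}.$$
On $\{|s|\ge1\}$, Lemma 7.2 and interpolation give $\|X(t)-X(t')\|_{C^{1,1/4}}\lesssim|t-t'|^{1/2}$.

All these increments are summable in $j$. The left side of the first assumption in (7.3) is therefore $O(h_0^{1/32})$. We now fix $h_0\le\delta/2$, independently of $L$, so small that both assumptions are improved by a factor of two. By continuity, $t_1=T^*$. Hence $T^*\le2h_0/\delta\le1$.

*Step 3: the limit.* The same estimates show that $X(t)$ converges in $C^{1,1/4}(\Sigma)$ as $t\uparrow T^*$. If $h(t)$ had a positive limit, then by (G1) the limit map would be a $C^1$ embedding. Theorem 1.1 gives a common lifespan to all data near such a map, so the solution would extend past $T^*$. This contradicts maximality.

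So $h(t)\to0$. By (7.4) and (G1),
$$|X(t)|_*\approx h(t)\approx T^*-t.$$
Passing to the limit in (G1) shows that $X(T^*)$ collapses the circle $s=s_*(T^*)$ and identifies no other points.

Finally, $X_0$ is bi-Lipschitz with a constant $O(1/h_0)$. It differs from the identity only on a cap of bounded radius, and all derivatives of the difference are bounded independently of $L$. Translate the centre of $\Sigma$ to the origin and dilate space and time by $\varepsilon=1/L$. This gives $X_0^\varepsilon$ and its solution, with $T_\varepsilon=\varepsilon T^*$. ∎

## Appendix A. Weighted positivity for axisymmetric fields

**Lemma A.1.** *Let $0\le\beta<1$ and $m=|x|^{-\beta}$. Let $v\in\dot H^1$ be axisymmetric and divergence free, with $\nabla v\in L^2(m)$. Then $v=\operatorname{curl}\Psi+v^\phi$ with $\Psi$ and $v^\phi$ azimuthal, and*
$$\int m\Big(|\nabla^2\Psi|^2+\frac{|\nabla\Psi|^2}{|x|^2}+\frac{|\Psi|^2}{|x|^4}+|\nabla v^\phi|^2+\frac{|v^\phi|^2}{|x|^2}\Big)\lesssim\int m|\nabla v|^2.\tag{A.1}$$
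*The field $v^m=\operatorname{curl}(m\Psi)+mv^\phi$ is divergence free, and*
$$\|\nabla v^m\|_{L^2(1/m)}\lesssim\|\nabla v\|_{L^2(m)},\qquad\int\nabla v:\nabla v^m\gtrsim\|\nabla v\|_{L^2(m)}^2.$$

*Proof.* Let $v^\phi$ and $v^{\mathrm p}$ be the odd and even parts of $v$ under reflection in a plane containing the axis. Solve $\operatorname{curl}\Psi=v^{\mathrm p}$ and $\operatorname{div}\Psi=0$, with $\nabla\Psi\in L^6$ and mean zero on $B_1$. By uniqueness, $\Psi$ is azimuthal.

The gradient $\nabla\Psi$ is a Calderón–Zygmund transform of $v^{\mathrm p}$, and both $m$ and $m|x|^{-2}$ are $A_2$ weights. Together with Hardy's inequality, this bounds every term in (A.1) except the third. For that term we use the Poincaré inequality on spheres, since azimuthal fields have zero spherical means. The upper bound for $v^m$ follows from (A.1). The field $v^m$ is divergence free because every azimuthal field is.

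For the lower bound we may assume, by (A.1) and density, that $\Psi$ and $v^\phi$ lie in $C_c^\infty(\mathbb R^3\setminus\{0\})$. The cross terms vanish by parity, so
$$\int\nabla v:\nabla v^m=\int\Delta\Psi\cdot\Delta(m\Psi)+\int m|\nabla v^\phi|^2-\frac12\int|v^\phi|^2\Delta m.$$
Here $\Delta m\le0$, and $\|\nabla^2\Psi\|_{L^2(m)}\lesssim\|\Delta\Psi\|_{L^2(m)}$. It therefore suffices to prove
$$\int\Delta f\,\Delta(mf)\gtrsim\int m|\Delta f|^2\tag{A.2}$$
for scalar functions $f$ with zero spherical means.

Write $f=|x|^{(1+\beta)/2}g(\log|x|,x/|x|)$. Take the Fourier transform in $\log|x|$, with dual variable $\tau$, and expand in spherical harmonics of degree $k\ge1$. Put $\zeta=\beta/2+i\tau$. The right side of (A.2) has the symbol
$$\big|(\zeta+\tfrac12-k)(\zeta+\tfrac32+k)\big|^2\lesssim(k^2+\tau^2)^2.$$
The left side has the symbol
$$\operatorname{Re}\Big[\big((k-\tfrac12)^2-\zeta^2\big)\big((k+\tfrac32)^2-\zeta^2\big)\Big]=(\tau^2+a_k)(\tau^2+b_k)-\beta^2\tau^2,$$
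where $a_k=(k-\frac12)^2-\beta^2/4$ and $b_k=(k+\frac32)^2-\beta^2/4$. Since $\beta<1$, we have $a_k\gtrsim k^2$ and $b_k\ge k^2+5$. The last symbol is thus at least $c(k^2+\tau^2)^2$, which proves (A.2). ∎
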